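\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propB}{Proposition B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\wh}{\widehat}
\newcommand{\ur}{\underline{r}}
\newcommand{\uR}{\underline{R}}
\newcommand{\ut}{\underline{t}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[All large products of simplices]{Sets of positive density contain\\ all large products of simplices}
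\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $\R^{d+1}$ of positive upper Banach density contains an isometric copy of every $d$-dimensional rectangle with sufficiently long sides, whatever their ratios. More generally, a single threshold works for all orthogonal products of simplices with large altitudes. Lyall and Magyar had obtained this for the dilates of one fixed product. In the dimensions they consider we show that rotations of size $O(h^{-1/2})$ suffice, where $h$ is the least altitude, and this exponent is optimal. With unrestricted rotations one spare dimension is enough, and none is needed if some factor has dimension at least three and bounded eccentricity. We also give a quantitative version with optimal dependence on the density, and an analogue for rectangles in the integer lattice.
\end{abstract}

\maketitle
\setlength{\parskip}{3pt}

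\section{Introduction}

\subsection{Existing Results I: Dilates of a Fixed Configuration in $\R^n$}

The \emph{upper Banach density} of a measurable set $S\subseteq\R^n$ is
\[\de^*(S)=\lim_{N\to\infty}\ \sup_{x\in\R^n}N^{-n}\,|S\cap(x+[0,N]^n)|.\]
Furstenberg, Katznelson and Weiss \cite{FKW} showed that a planar set with $\de^*(S)>0$ realizes every large distance. Bourgain \cite{B} extended this to the large dilates of a non-degenerate simplex with $n$ vertices in $\R^n$. Our starting point is the following generalization.

\begin{thmA}[Lyall and Magyar \cite{LM}]
Let $\R^n=\R^{n_1}\times\cdots\times\R^{n_d}$ and $\De=\De_1\times\cdots\times\De_d$, where $\De_i\subseteq\R^{n_i}$ is a non-degenerate simplex with $n_i$ vertices.
\begin{itemize}
\item[(i)] If $\de^*(S)>0$, then $S$ contains an isometric copy of $\la\De$ for every $\la\geq\la_0(S,\De)$.
\item[(ii)] If $S\subseteq[0,1]^n$ and $|S|\geq\de$, then the same holds for every $\la$ in an interval of length $c(\de,\De)>0$.
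\end{itemize}
\end{thmA}

In particular $d$-dimensional rectangles are found in $\R^{2d}$. The tower-type bound for $c(\de,\De)$ in \cite{LM} was improved to $\exp(-\de^{-C_\De})$ by Durcik and Kova\v{c} \cite{DK} for rectangles, and by Durcik and Stip\v{c}i\'c \cite{DS} in general. For a single integral simplex in high dimensions, Lott, Magyar and Ponagandla \cite{LMP} find one similar copy of size polynomial in $\de$. Kova\v{c} treated rectangles whose sides are fixed powers of $\la$ in \cite{K1}, and found $d$-dimensional rectangles of every large volume in $\R^{d+1}$ in \cite{K2}. Recently Magyar and Sun \cite{MS} extended Part (i) to every fixed spherical configuration, in sufficiently high dimensions.

Each of these results concerns a family with one parameter, chosen before the threshold. We show that for products of simplices the threshold can be chosen first.

\subsection{New Results I: All Large Rectangles and Products of Simplices in $\R^n$}

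A sequence of positive numbers is \emph{lacunary} if each term is at most half of the preceding one.

\begin{thm}\label{Rect}
Let $n\geq d+1$.
\begin{itemize}
\item[(i)] If $S\subseteq\R^n$ and $\de^*(S)>0$, then there is $\la_0=\la_0(S)$ such that $S$ contains an isometric copy of the vertex set of every $d$-dimensional rectangle with all sides at least $\la_0$.
\item[(ii)] Let $S\subseteq[0,1]^n$ with $|S|\geq\de>0$. Take $J\geq C_n\log(2/\de)$ such rectangles with sides at most $1$, whose $i$-th sides form a lacunary sequence for each $i$. Then $S$ contains an isometric copy of one of them.
\end{itemize}
\end{thm}

A \emph{$k$-simplex} $\De$ is a set of $k+1\geq2$ affinely independent points. We write $h(\De)$ for its least altitude, that is, the least distance from a vertex to the affine span of the others. Fix $k_1,\dots,k_d\geq1$. By a \emph{product} we mean an orthogonal product $\De=\De_1\times\cdots\times\De_d$ in which $\De_i$ is a $k_i$-simplex. We call a sequence of products $\De^1,\dots,\De^J$ \emph{lacunary} if
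\[\diam\De^1_i\leq1\qquad\text{and}\qquad\diam\De_i^{j+1}\leq\tfrac12h(\De_i^j)\qquad(1\leq i\leq d,\ 1\leq j<J).\]
Neither the shapes of the factors nor their relative sizes are restricted.

\begin{thm}\label{Prod}
Let $\R^n=\R^{n_1}\times\cdots\times\R^{n_d}$ with $n_i\geq k_i+1$, and consider products with $\De_i\subseteq\R^{n_i}$.
\begin{itemize}
\item[(i)] If $S\subseteq\R^n$ and $\de^*(S)>0$, then there is $\la_0=\la_0(S)$ such that $S$ contains an isometric copy of every product with $\min_ih(\De_i)\geq\la_0$.
\item[(ii)] If $S\subseteq[0,1]^n$ and $|S|\geq\de>0$, then $S$ contains an isometric copy of some member of every lacunary sequence of $J\geq C_n\log(2/\de)$ products.
\end{itemize}
Moreover, the copies have the form $x+U_1\De_1\times\cdots\times U_d\De_d$ with $U_i\in SO(n_i)$, and in \emph{(i)} one can ensure that
\begin{equation}\label{rot}
\|U_i-I\|\leq\bigl(\la_0/h(\De_i)\bigr)^{1/2}\qquad(1\leq i\leq d).
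\end{equation}
\end{thm}

Theorem \ref{Prod} uses one spare dimension for each factor, as does Theorem A. If arbitrary isometries are allowed, the factors can share a spare dimension, and often none is needed.

\begin{thm}\label{Dim}
Let $k=k_1+\cdots+k_d$. Statements \emph{(i)} and \emph{(ii)} of Theorem \ref{Prod} hold in $\R^n$ in both of the following cases.
\begin{itemize}
\item[(a)] $n\geq k+1$, for all products.
\item[(b)] $n=k$ and $k_1\geq3$, for all products with $\diam\De_1\leq A\,h(\De_1)$. Here $A\geq1$ is arbitrary, and $\la_0$ and $C_n$ may depend on it.
\end{itemize}
\end{thm}

Theorem \ref{Rect} is Part (a) with $k_1=\cdots=k_d=1$.

\emph{Quantitative Remark.} Let $M\geq2$. In the setting of (ii) there is a scale $\la\geq(\de/2)^{C\log M}$ such that $S$ contains a copy of \emph{every} product under consideration with $\la\leq h(\De_i)\leq\diam\De_i\leq M\la$ for all $i$. Otherwise, one missing product for each $\la=(2M)^{-j}$, $1\leq j\leq J$, would give a lacunary sequence. In particular Theorem A holds with $c(\de,\De)\geq c_\De\de^{C_\De}$. A cube of volume $\de$ shows that this polynomial bound and the logarithm in (ii) are optimal up to the constants.

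Other features of the theorems are explained by the set $S_0=\{x:\dist(x,\Z^n)<1/10\}$. It is symmetric, and no sum of four of its points has length $1/2$.
\begin{itemize}
\item Altitudes cannot be replaced by edge lengths, since $S_0$ contains no isosceles triangle of height $1/4$.
\item There is no uniform threshold for spherical configurations in any dimension, even for shapes tending to a square. Indeed $S_0$ contains no isosceles trapezoid with parallel sides $s$ and $s+1/2$.
\item Part (a) fails for $n=k\leq2$. This is clear for $n=1$. For $n=2$ the set $S_0$ is invariant under a quarter turn, so it contains no right triangle with legs $s$ and $s+1/2$, and hence no rectangle with these sides.
\item The exponent in \eqref{rot} is optimal. Take a regular simplex with an edge $(N+\frac12)e_1$, where $N$ is a positive integer. After rotation by $U$ this edge has first coordinate $(N+\frac12)(1-\frac12|Ue_1-e_1|^2)$, which is within $1/5$ of an integer only if $\|U-I\|\geq cN^{-1/2}$.
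\end{itemize}

We do not settle the case $n=k\geq3$ when every factor is a segment or a triangle. In particular we do not know whether Theorem \ref{Rect} holds for $n=d\geq3$. Nor do we know whether the parameter $A$ is needed in (b).

\subsection{Existing Results II: Distances and Rectangles in $\Z^n$}

Magyar \cite{M} proved that a subset of $\Z^5$ of upper Banach density at least $\de$ realizes the distance $q_0\sqrt N$ for all large integers $N$, where $q_0=q_0(\de)$. In \cite{LM} this is extended to the dilates of a fixed rectangle in $\Z^{5d}$, with a tower-type bound for $q_0$. We shall use the estimate behind the first result, which rests on \cite{MSW}.

\begin{propB}[Magyar \cite{M}; see also \cite{LM2}]
Let $0<\eps\leq1$ and $p=\lcm\{1\leq q\leq C\eps^{-2}\}$, with $C$ a suitable absolute constant. The Fourier transform of the uniform probability measure on $\{y\in\Z^5:|y|^2=N\}$ has modulus at most $\eps$ at $\xi$ whenever $N\geq C_\eps$ and $\dist(\xi,p^{-1}\Z^5)\geq C_\eps N^{-1/2}$.
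\end{propB}

\subsection{New Results II: All Large Rectangles in $\Z^n$}

\begin{thm}\label{RectZ}
For $0<\de\leq1$ there is a positive integer $q_0\leq\exp(C_d\,\de^{-3\cdot2^d})$ with the following property. If $S\subseteq\Z^{5d}$ has upper Banach density at least $\de$, then for all integers $N_1,\dots,N_d\geq N_0(S)$ it contains a set $\{x_1,x_1'\}\times\cdots\times\{x_d,x_d'\}$ with $x_i,x_i'\in\Z^5$ and $|x_i-x_i'|=q_0\sqrt{N_i}$.
\end{thm}

One exponential is unavoidable: as observed in \cite{LM}, every integer up to $\de^{-1/5d}$ must divide $q_0$.

\subsection{Notations and Outline}

Constants $C,c>0$ may depend on the dimensions, and in Section \ref{critical} on $A$, but never otherwise on the simplices. Matrices carry the operator norm and compact groups carry normalized Haar measure. We put $e(s)=e^{2\pi is}$. Discarding a null set, we assume that $S$ is Borel.

We compare the number of copies of a product with an energy that is monotone in the scale of each factor separately. The factors are inserted one at a time. The errors are controlled by an upper bound with constant one, which is why the shapes play no role and no regularity lemma is required.

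Several ingredients have precedents. Rotating one vertex about the opposite face is Bourgain's idea \cite{B}. Our energies are Gaussian versions of the local box averages of \cite{LM}, and Gaussian smoothing is used in \cite{DK,K1,DS}. Exponential decay of the density in the number of widely separated missing distances was proved by Bukh \cite{Bu}. Lemma \ref{scale} is akin to the induction on scales in \cite{LMP}, and Lemma \ref{prune} to the use of Frostman measures in \cite{IM,KOS}. The method for obtaining \eqref{split} follows Ricci and Stein \cite{RS}.

Section \ref{model} proves Theorem \ref{RectZ}, where the comparison is simplest. Section \ref{base} treats a single simplex. Section \ref{general} proves Theorem \ref{Prod} and Theorem \ref{Dim}(a), and Section \ref{critical} proves Theorem \ref{Dim}(b).

\section{Model case: rectangles in $\Z^{5d}$}\label{model}

Choose cubes $Q$, with side length tending to infinity, on which the density of $S$ tends to a limit at least $\de$. After passing to a subsequence, the limit
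\[\rho(X)=\lim|Q|^{-1}\,\#\{x:x+X\subseteq S\cap Q\}\]
exists for every finite non-empty $X\subseteq\Z^{5d}$. For finitely supported symmetric probability measures $\nu_i$ on $\Z^5$ let
\[\NN(\nu_1,\dots,\nu_d)=\sum_{y_1,\dots,y_d}\rho\bigl(\{0,y_1\}\times\cdots\times\{0,y_d\}\bigr)\,\nu_1(y_1)\cdots\nu_d(y_d).\]
As a function of $y_i$, the density in this sum is a limit of autocorrelations, so it is positive definite. Hence, with the other measures fixed,
\begin{equation}\label{spec}
\NN(\nu_1,\dots,\nu_d)=\int\wh\nu_i\,d\omega\qquad\text{for a measure $\omega\geq0$ of mass at most $1$.}
\end{equation}

For $q\mid L$ let $F_{q,L}$ be the law of the difference of two independent uniform points of $q\Z^5\cap[0,L)^5$, and put $E(q,L)=\NN(F_{q,L},\dots,F_{q,L})$. Repeated use of Cauchy--Schwarz gives $\de^{2^d}\leq E(q,L)\leq1$. If $q\mid q'\mid L\mid L'$, then $q\Z^5\cap[0,L')^5$ is tiled by translates of $q'\Z^5\cap[0,L)^5$, so
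\[0\leq\wh F_{q,L'}\leq\wh F_{q',L}\leq1.\]
By \eqref{spec} we get $E(q,L')\leq E(q',L)$. Write $E(q)=\inf_LE(q,L)$.

\begin{proof}[Proof of Theorem \ref{RectZ}]
Let $\eps=\de^{2^d}/(2^{d+2}(d+1))$, take $p$ from Proposition B, and set $q_0=p^{\lceil1/\eps\rceil}$. Then $q_0\leq\exp(C\eps^{-3})$. By the pigeonhole principle some power $q$ of $p$ dividing $q_0$ satisfies $E(pq)\leq E(q)+\eps$. Fix $L$ with $E(pq,L)\leq E(q)+2\eps$ and put $F=F_{pq,L}$.

Let $\si_i$ be the uniform measure on $\{qy:y\in\Z^5,\ |y|^2=N_i\}$. Since $\wh F=1$ on $(pq)^{-1}\Z^5$, Proposition B gives $|\wh\si_i|(1-\wh F)\leq\eps$ once $N_i\geq N_0(\eps,L)$. Given such $N_1,\dots,N_d$, let $F'=F_{q,L'}$, where $L'$ is a multiple of $L$ so large that $\wh F'(1-\wh\si_i)\leq\eps$ for all $i$. This is possible because $\wh\si_i=1$ on $q^{-1}\Z^5$. The identity
\[\wh\si_i-\wh F'=\wh\si_i(\wh F-\wh F')+\wh\si_i(1-\wh F)-\wh F'(1-\wh\si_i)\]
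now yields
\begin{equation}\label{sandwich}
2\wh F'-\wh F-2\eps\leq\wh\si_i\leq\wh F+2\eps.
\end{equation}

Put $T_i=\NN(\si_1,\dots,\si_i,F',\dots,F')$, so that $T_0\geq E(q)$. Use the lower bound in \eqref{sandwich} in the $i$-th argument. In the resulting negative term use the upper bound in the earlier arguments and $\wh F'\leq\wh F$ in the later ones. This gives
\[T_i\geq2T_{i-1}-E(pq,L)-2i\eps\geq2T_{i-1}-E(q)-2(d+1)\eps.\]
Hence $T_d\geq E(q)-2^{d+1}(d+1)\eps>0$, and $S$ contains a rectangle of the required form with sides $q\sqrt{N_i}$. Replacing $N_i$ by $(q_0/q)^2N_i$ finishes the proof.
\end{proof}

\section{The base case: a single simplex}\label{base}

Let $K\geq2$. For a finite measure $\mu$ on $(\R^n)^K$ define
\[\mu(g_1,\dots,g_K)=\iint\prod_{j=1}^Kg_j(x+y_j)\,dx\,d\mu(y_1,\dots,y_K),\qquad\mu[g]=\mu(g,\dots,g).\]
If $\mu$ is a probability measure, H\"older's inequality gives $|\mu(g_1,\dots,g_K)|\leq\prod_j\|g_j\|_K$.

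Let $\varphi_t(x)=t^{-n}e^{-\pi|x|^2/t^2}$ and $P_tg=g*\varphi_t$, so that $P_sP_t=P_{\sqrt{s^2+t^2}}$. Let $\ga_t$ be the law of $K$ independent points with density $\varphi_t$. For $g\geq0$ the quantity
\[\ga_t[g]=\|P_tg\|_K^K\]
is non-increasing in $t$.

Let $0<2r\leq R$. We call a probability measure $\mu$ on $(\R^n)^K$ \emph{$(r,R)$-smoothing}, with constants $C_0$ and $0<\kappa\leq1$, if it is supported on tuples of diameter at most $R$ and
\begin{equation}\label{smooth}
|\mu(g_1,\dots,g_j-P_tg_j,\dots,g_K)|\leq C_0\,(t/r)^\kappa\prod_{l=1}^K\|g_l\|_K
\end{equation}
for all $j$, all $t>0$ and all $g_l\in L^K$. For $t\geq r$ this is automatic with $C_0=2$. In statements about smoothing measures, all constants may depend on $K$, $C_0$ and $\kappa$.

We need two lemmas. The first supplies smoothing measures, and the second compares them with the measures $\ga_t$.

\begin{lem}[Smoothing with a spare dimension]\label{sub}
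Let $\De\subseteq\R^n$ be a simplex with $K\leq n$ vertices and let $0<\theta\leq1$. Let $U\in O(n)$ be random, with density $w$ proportional to $\max(\theta-\|U-I\|,0)$. Then the law of $U\De$ is $(\theta^2h(\De)/2,\,\diam\De)$-smoothing, with constants depending only on $n$. The same holds with $\theta=1$ and $w\equiv1$.
\end{lem}

\begin{lem}\label{one}
Let $\mu$ be $(r,R)$-smoothing and put $t_m=2^{-m}r$. If $0\leq g\in L^K$ and $t=t_{m_0}$ with $m_0\geq0$, then
\begin{gather}
\bigl|\mu[g]-\mu[P_tg]\bigr|\leq C\sum_{m>m_0}2^{-\kappa m}\,\ga_{t_m}[g],\label{high}\\
0\leq\ga_t[g]-\mu[P_tg]\leq C\bigl(\ga_t[g]-\ga_R[g]\bigr)^{1/K}\ga_t[g]^{1-1/K}.\label{low}
\end{gather}
The constants do not depend on $m_0$ or on $R/r$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{sub}]
Let $t\leq r=\theta^2h(\De)/2$ and $\tau=(t/r)^{1/3}$. Translating $\De$ does not change the form, so we may put the foot of the altitude from the $j$-th vertex at the origin. That vertex is then $he_1$, with $|e_1|=1$ and $h\geq h(\De)$. Choose a unit vector $e_2$ orthogonal to $\De$, and let $Z_s$ be the rotation by the angle $s$ in the plane of $e_1$ and $e_2$. It fixes all the other vertices.

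Balls of radius $\theta$ in $O(n)$ have measure comparable to $\theta^{n(n-1)/2}$. Hence for $0\leq s\leq\tau\theta$ the laws of $U$ and $UZ_s$ differ by at most $C\tau$ in total variation. At a cost of $C\tau\prod_l\|g_l\|_K$ we may therefore replace the $j$-th factor in \eqref{smooth} by
\[\mathcal Ag_j(x,U)=\frac1{\tau\theta}\int_0^{\tau\theta}(g_j-P_tg_j)(x+hUZ_se_1)\,ds.\]
For fixed $U$ this operator has the Fourier multiplier
\[a(U,\xi)=\bigl(1-e^{-\pi t^2|\xi|^2}\bigr)\frac1{\tau\theta}\int_0^{\tau\theta}e(h\,\xi\cdot UZ_se_1)\,ds.\]
The derivative of the phase is the sinusoid $h\,\xi\cdot UZ_se_2$. If $|\xi\cdot Ue_2|\geq2\tau\theta|\xi|$, it has modulus at least $h\tau\theta|\xi|$ on the whole interval, and the first derivative test gives
\[|a(U,\xi)|\leq\frac{Ct|\xi|}{h\tau^2\theta^2|\xi|}\leq C\tau.\]

The point $Ue_2$ lies in a spherical cap of radius $C\theta$ and has density at most $C\theta^{1-n}$ there. So for each $\xi\neq0$ the event $|\xi\cdot Ue_2|<2\tau\theta|\xi|$ has probability at most $C\tau$. Thus $\int|a(U,\xi)|^2w(U)\,dU\leq C\tau$, and by Plancherel $\mathcal A$ maps $L^2$ to $L^2(w\,dU\,dx)$ with norm at most $C\tau^{1/2}$. Its norm on $L^\infty$ is at most $2$, so by interpolation its norm on $L^K$ is at most $C\tau^{1/K}$. H\"older's inequality gives \eqref{smooth} with $\kappa=1/(3K)$.
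\end{proof}

\begin{proof}[Proof of Lemma \ref{one}]
We have $P_{t_{m-1}}g=P_{\sqrt3t_m}P_{t_m}g$. Changing one function at a time and using \eqref{smooth}, we obtain
\[\bigl|\mu[P_{t_m}g]-\mu[P_{t_{m-1}}g]\bigr|\leq C2^{-\kappa m}\|P_{t_m}g\|_K^K.\]
Since $P_{t_m}g\to g$ in $L^K$, summing over $m>m_0$ proves \eqref{high}.

The first inequality in \eqref{low} is H\"older's. For the second we use the elementary inequality
\[|a-b|^K\leq a^K-b^K-Kb^{K-1}(a-b)\qquad(a,b\geq0).\]
Take $a=P_tg(x+y)$ and $b=P_Rg(x)$, and integrate against $\varphi_s(y)\,dy\,dx$ with $s^2=R^2-t^2$. The linear term vanishes, leaving
\[\int\|P_tg(\cdot+y)-P_Rg\|_K^K\,\varphi_s(y)\,dy\leq\ga_t[g]-\ga_R[g].\]
Since $R/2\leq s\leq R$, we have $\varphi_s(y)\geq cR^{-n}$ for $|y|\leq2R$. Given $|z|\leq R$, compare both $P_tg(\cdot+y+z)$ and $P_tg(\cdot+y)$ with $P_Rg$ and average over $|y|\leq R$. This gives
\[\|P_tg(\cdot+z)-P_tg\|_K\leq C\bigl(\ga_t[g]-\ga_R[g]\bigr)^{1/K}.\]
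Now \eqref{low} follows on replacing $y_2,\dots,y_K$ by $y_1$, one at a time, in the definition of $\mu[P_tg]$.
\end{proof}

\section{Proof of Theorem \ref{Prod} and Theorem \ref{Dim}(a): The general case}\label{general}

\subsection{Two counting forms}

Let $S\subseteq[0,1]^n$ with $|S|\geq\de$, and let $K_1,\dots,K_d\geq2$. We define $\NN(\mu_1,\dots,\mu_d)$ in two settings. In both, $\mu_i$ is a finite measure on $K_i$-tuples $Y_i$ in a subspace $V_i\subseteq\R^n$. For a finite set $X$ we write $\mathbf 1_S(X)=\prod_{x\in X}1_S(x)$, and sums of tuples are sumsets.

\emph{Setting I.} Here $\R^n=V_1\oplus\cdots\oplus V_d$ with $V_i=\R^{n_i}$, and
\[\NN(\mu_1,\dots,\mu_d)=\iint\mathbf 1_S(x+Y_1+\cdots+Y_d)\,dx\,d\mu_1(Y_1)\cdots d\mu_d(Y_d).\]

\emph{Setting II.} Here $\R^n=W_0\oplus W_1\oplus\cdots\oplus W_d$ orthogonally, with $\dim W_0\geq1$ and $\dim W_i=K_i-1$ for $i\geq1$. We put $V_i=W_0\oplus W_i$, so that $\dim V_i\geq K_i$, and we allow only $O(V_i)$-invariant measures $\mu_i$. Each $K_i$-tuple $Y_i$ is congruent to a tuple $Y_i'$ in $W_i$, and we set
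\[\NN(\mu_1,\dots,\mu_d)=\iint_{O(n)}\int\mathbf 1_S\bigl(U(x+Y_1'+\cdots+Y_d')\bigr)\,dx\,dU\,d\mu_1(Y_1)\cdots d\mu_d(Y_d).\]
This does not depend on the choice of the $Y_i'$.

In either setting, if each $\mu_i$ is supported on copies of $\De_i$ and $\NN(\mu_1,\dots,\mu_d)>0$, then $S$ contains a copy of $\De_1\times\cdots\times\De_d$.

Both forms have the following \emph{fibre property}. Given $i$ and the measures $\mu_l$ with $l\neq i$, there is a measure $\PP$ on a family of indicator functions $g$ of bounded subsets of $V_i$ such that, for every allowed $\mu_i$,
\begin{equation}\label{fibre}
\NN(\mu_1,\dots,\mu_d)=\int\mu_i[g]\,d\PP(g).
\end{equation}
To see this in Setting II, write $x=v+z$ with $v\in V_i$ and $z\in V_i^\perp$, and put
\begin{equation}\label{gdef}
g(v)=\mathbf 1_S\Bigl(U\Bigl(v+z+\sum_{l\neq i}Y_l'\Bigr)\Bigr).
\end{equation}
Let $\PP$ be integration over $U$, $z$ and the $Y_l$ with $l\neq i$. In the definition of $\NN$, replace $U$ by $UU'$ and average over $U'\in O(V_i)$. The integral in $v$ and $U'$ becomes $\iint\prod_{y\in Y_i'}g(U'(v+y))\,dv\,dU'$, which is unchanged if $Y_i'$ is replaced by $Y_i$. Since $\mu_i$ is invariant, integrating in $Y_i$ gives $\mu_i[g]$. In Setting I omit $U$ and the primes; then \eqref{fibre} is Fubini's theorem.

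By \eqref{fibre}, an inequality $\mu_i[g]\leq\mu_i'[g]$ that holds for all $g\geq0$ may be applied in the $i$-th argument of $\NN$. In particular the \emph{energy}
\[E(\ut)=\NN(\ga_{t_1},\dots,\ga_{t_d}),\qquad\ut=(t_1,\dots,t_d),\]
is non-increasing in each $t_i$. Here $\ga_{t_i}$ is taken on $V_i^{K_i}$.

\subsection{Reduction to a counting lemma}

We shall prove the following in both settings.

\begin{prop}\label{main}
Let $J\geq C\log(2/\de)$. For $1\leq i\leq d$ and $1\leq j\leq J$ let $\mu_i^j$ be an allowed $(r_i^j,R_i^j)$-smoothing measure, with common constants. Suppose that
\begin{equation}\label{chain}
R_i^1\leq1,\qquad0<2r_i^j\leq R_i^j\quad(j\leq J),\qquad R_i^{j+1}\leq r_i^j\quad(j<J).
\end{equation}
Then $\NN(\mu_1^j,\dots,\mu_d^j)>0$ for some $j$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Prod} and Theorem \ref{Dim}(a)]
Take $K_i=k_i+1$. Use Setting I for Theorem \ref{Prod}, and Setting II with $w\equiv1$ for Theorem \ref{Dim}(a). Statement (ii) follows from Proposition \ref{main} and Lemma \ref{sub} with $\theta=1$.

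Suppose that (i), including \eqref{rot}, fails for a set $S$ and every $\la_0$. Let $J$ correspond to $\de=\de^*(S)/2$. Put $\la_J=1$. For $j=J,J-1,\dots,1$ choose a product $\De^j$ for which the statement with $\la_0=\la_j$ fails, and set $\la_{j-1}=2\max_i\diam\De_i^j$. Lemma \ref{sub}, applied to $\De_i^j$ with $\theta=(\la_j/h(\De_i^j))^{1/2}$, gives a $(\la_j/2,\diam\De_i^j)$-smoothing measure that involves only rotations obeying \eqref{rot}.

Choose a cube of side at least $\max_i\diam\De_i^1$ on which $S$ has density at least $\de$, and rescale it to $[0,1]^n$. Then \eqref{chain} holds, and Proposition \ref{main} gives a contradiction. Without \eqref{rot}, the same selection of products shows directly that (ii) implies (i). This covers Theorem \ref{Dim}(a).
\end{proof}

Proposition \ref{main} follows from the next two lemmas, on taking $\eps=1/2$ and $B=E(\uR^j)$.

\begin{lem}[Choice of scales]\label{scale}
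Let $\eta>0$ and $J\geq C_\eta\log(2/\de)$, and assume \eqref{chain}. Then there is $j\leq J$ with $E(\uR^j)>0$ and
\[E(2^{-m}\ur^j)\leq2^{\eta(m+1)}E(\uR^j)\qquad\text{for all integers }m\geq0.\]
\end{lem}

\begin{lem}[Counting Lemma]\label{count}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $\NN$ be any form with the fibre property, let $\mu_i$ be allowed $(r_i,R_i)$-smoothing measures, and let $B>0$ satisfy
\begin{equation}\label{hyp}
E(2^{-m}\ur)\leq2^{\eta(m+1)}B\qquad\text{for all integers }m\geq0.
\end{equation}
Then $\NN(\mu_1,\dots,\mu_d)\leq(1+\eps)B$. If also $E(\uR)\geq B$, then $\NN(\mu_1,\dots,\mu_d)\geq(1-\eps)B$.
\end{lem}

\subsection{Proof of Lemmas \ref{scale} and \ref{count}}

\begin{proof}[Proof of Lemma \ref{scale}]
Let $\ga_0$ be the point mass at the zero tuple. Then $E(\ut)\leq E(0,\dots,0)=|S|\leq1$. Each function $g$ in \eqref{fibre} is the indicator of a set of diameter at most $\sqrt n$, so
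\[\ga_1[g]\geq c\Bigl(\int g\Bigr)^{K_i}=c\,\ga_0[g]^{K_i}.\]
When the other arguments are probability measures we have $\PP(g\not\equiv0)\leq C$, because $z$ is then confined to a set of bounded diameter once the other variables are fixed. H\"older's inequality therefore gives $E(\dots,1,\dots)\geq c\,E(\dots,0,\dots)^{K_i}$ in the $i$-th variable. Hence
\[E(\uR^1)\geq E(1,\dots,1)\geq c\,\de^{K_1\cdots K_d}.\]

Extend the sequence by $\uR^{J+1+m}=2^{-m}\ur^J$ for $m\geq0$, and choose $j\geq1$ to maximize $2^{-\eta j}E(\uR^j)$. Comparison with the index $1$ gives $2^{-\eta(j-1)}\geq c\,\de^{K_1\cdots K_d}$, so $j\leq J$. By \eqref{chain} we have $\uR^{j+m+1}\leq2^{-m}\ur^j$ in each coordinate. Thus
\[E(2^{-m}\ur^j)\leq E(\uR^{j+m+1})\leq2^{\eta(m+1)}E(\uR^j).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
We first choose a large integer $m_0$, and then a small $\eta\leq\min(\kappa/2,1/m_0)$. Put $t_i=2^{-m_0}r_i$. Let $\tilde\mu_i=\mu_i*\ga_{t_i}$, an allowed measure with $\tilde\mu_i[g]=\mu_i[P_{t_i}g]$, and let
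\[\nu_i=C\sum_{m>m_0}2^{-\kappa m}\ga_{2^{-m}r_i}.\]
For $g\geq0$, Lemma \ref{one} gives
\[|\mu_i[g]-\tilde\mu_i[g]|\leq\nu_i[g],\qquad\tilde\mu_i[g]\leq\ga_{t_i}[g],\qquad\mu_i[g]\leq(\ga_{t_i}+\nu_i)[g].\]
Replacing one argument at a time and using \eqref{fibre}, we get
\[|\NN(\mu_1,\dots,\mu_d)-\NN(\tilde\mu_1,\dots,\tilde\mu_d)|\leq\sum_{i=1}^d\NN(\ga_{t_1},\dots,\ga_{t_{i-1}},\nu_i,\ga_{t_{i+1}}+\nu_{i+1},\dots,\ga_{t_d}+\nu_d).\]
Monotonicity and \eqref{hyp} imply $E(2^{-m_1}r_1,\dots,2^{-m_d}r_d)\leq2^{\eta(1+m_1+\cdots+m_d)}B$. So the right side is at most $C2^{-\kappa m_0/2}B$, and we fix $m_0$ to make this at most $\eps B/2$.

Put $\eta'=2^{\eta(m_0+1)}-1$, which tends to $0$ with $\eta$. The upper bound follows from
\[\NN(\tilde\mu_1,\dots,\tilde\mu_d)\leq E(\ut)\leq(1+\eta')B.\]

For the lower bound let
\[T_i=\NN(\tilde\mu_1,\dots,\tilde\mu_i,\ga_{R_{i+1}},\dots,\ga_{R_d}),\qquad T_i'=\NN(\tilde\mu_1,\dots,\tilde\mu_{i-1},\ga_{t_i},\ga_{R_{i+1}},\dots,\ga_{R_d}).\]
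Then $T_0\geq B$ and $T_{i-1}\leq T_i'\leq E(\ut)\leq(1+\eta')B$. The three numbers $T_{i-1},T_i',T_i$ differ only in the $i$-th argument. Integrating \eqref{low} against the corresponding $\PP$ and using H\"older's inequality, we obtain
\[T_i\geq T_i'-C\,(T_i'-T_{i-1})^{1/K_i}(T_i')^{1-1/K_i}.\]
By induction $T_i\geq(1-\eps_i)B$, where $\eps_0=0$ and $\eps_i=\eps_{i-1}+C(\eta'+\eps_{i-1})^{1/K_i}$. For small $\eta$ we have $\eps_d\leq\eps/2$, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{Dim}(b): The critical dimension}\label{critical}

We temporarily replace $\De_1$ by a pair of points, which frees dimensions for the other factors. The Counting Lemma then produces a fibre that is well distributed in $L^2$, and we look for $\De_1$ inside that fibre. This requires two more lemmas.

\begin{lem}[Smoothing without a spare dimension]\label{hinge}
Let $n\geq3$, and let $\De\subseteq\R^n$ be an $n$-simplex with $\diam\De\leq A\,h(\De)$. If $U$ is uniform in $O(n)$, then the law of $U\De$ is $(h(\De)/2,\diam\De)$-smoothing, with constants depending only on $n$ and $A$.
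\end{lem}

\begin{lem}[An $L^2$ criterion]\label{prune}
Let $\mu$ be an $(r,R)$-smoothing measure on $(\R^n)^K$. Put $t_m=2^{-m}r$ and $\beta=\kappa/(2K)$. There is $\eps_*=\eps_*(n,K,C_0,\kappa)>0$ such that $\mu[g]>0$ for every bounded, compactly supported $g\geq0$ with
\begin{equation}\label{L2}
\sum_{m\geq0}2^{-\beta m}\bigl(\|P_{t_m}g\|_2^2-\|P_Rg\|_2^2\bigr)<\eps_*\|P_Rg\|_2^2.
\end{equation}
\end{lem}

\subsection{Reduction to Lemmas \ref{hinge} and \ref{prune}}

As we saw above, it suffices to prove statement (ii). Use Setting II with $K_1=2$ and $K_i=k_i+1$ for $i\geq2$. Then $\dim W_0=k_1-1$ and $\dim V_1=k_1$. Take $\beta$ and $\eps_*$ from Lemma \ref{prune}, for the constants that Lemma \ref{hinge} provides in $\R^{k_1}$. Choose $\eps>0$, and then $\eta>0$ small enough for Lemma \ref{count}, so that $2^\eta\leq1+\eps$ and
\begin{equation}\label{choice}
\sum_{m\geq0}2^{-\beta m}\bigl((1+\eps)2^{\eta m}-(1-\eps)\bigr)<(1-\eps)\eps_*.
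\end{equation}

Apply Lemma \ref{scale} with $r_i^j=h(\De_i^j)/2$ and $R_i^j=\diam\De_i^j$, and drop the resulting index $j$ from the notation. Put $B=E(\uR)$ and $t_m=2^{-m}r_1$. For $i\geq2$ let $\mu_i$ be the law of a uniformly rotated copy of $\De_i$ in $V_i$. It is $(r_i,R_i)$-smoothing by Lemma \ref{sub}. Let $\PP$ be the measure in \eqref{fibre} for $i=1$ and these $\mu_2,\dots,\mu_d$.

Freezing the first argument of $\NN$ leaves a form with the fibre property. By monotonicity, the form frozen at $\ga_{t_m}$ satisfies \eqref{hyp} with $2^{\eta m}B$ in place of $B$. The form frozen at $\ga_{R_1}$ satisfies both hypotheses of Lemma \ref{count}. Since $K_1=2$, that lemma gives
\[\int\|P_{t_m}g\|_2^2\,d\PP(g)\leq(1+\eps)2^{\eta m}B,\qquad\int\|P_{R_1}g\|_2^2\,d\PP(g)\geq(1-\eps)B.\]
(For $d=1$ these are immediate from Lemma \ref{scale}.) By \eqref{choice}, the inequality \eqref{L2} with $R=R_1$ holds for a set of $g$ of positive $\PP$-measure. For such $g$, Lemmas \ref{hinge} and \ref{prune} give a copy $\De_1'\subseteq V_1$ of $\De_1$ on which $g=1$. By \eqref{gdef}, the set $S$ contains $U(z+\De_1'+Y_2'+\cdots+Y_d')$, which is an isometric copy of $\De$. \qed

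\subsection{Proof of Lemmas \ref{hinge} and \ref{prune}}

\begin{proof}[Proof of Lemma \ref{hinge}]
Write $\De=\{v_0,\dots,v_n\}$ and $K=n+1$. By relabelling and scaling it suffices to prove \eqref{smooth} at $v_0$, with $h(\De)=1$ and $t\leq1$. We may assume that $v_1=0$ and that the affine span of $v_3,\dots,v_n$ is parallel to $\{0\}\times\R^{n-3}$. The projection of $\De$ to $\R^3$ is then a non-degenerate tetrahedron $\{\bar v_0,\bar v_1,\bar v_2,\bar v_3\}$, belonging to a compact family determined by $n$ and $A$.

Let the group $H$ of orientation preserving isometries of $\R^3$ act on the first three coordinates. Rotations about the line $\ell=\bar v_2\bar v_3$ fix $v_2,\dots,v_n$. Rotations about $\ell'=\bar v_0\bar v_1$ fix $v_0$ and $v_1$.

\emph{Step 1: Alternating rotations.} Let $\nu$ be the law of the product of $2M$ independent uniform rotations, taken alternately about $\ell'$ and $\ell$. We claim that there is $M=M(n,A)$ such that for every $0<\tau\leq1$
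\begin{equation}\label{split}
\nu=\nu_1+\nu_2,\qquad\text{$\nu_1\geq0$ has density at most $C/\tau$ on $H$,}\qquad\text{$\nu_2\geq0$ has mass at most $C\tau^c$.}
\end{equation}

Let $\mathfrak a$ be the Lie algebra generated by the infinitesimal rotations $X,X'$ about $\ell,\ell'$. These lines are not parallel, so $\mathfrak a$ projects onto $\mathfrak{so}(3)$. The kernel is an invariant space of translations, hence is $0$ or $\R^3$. If it were $0$, then $\mathfrak a$ would generate a compact group, and a fixed point of that group would lie on both lines. As the lines are skew, $\mathfrak a$ is the whole Lie algebra of $H$.

Consider the vectors $\Ad(b)X$ and $\Ad(b)X'$, with $b$ a finite product of rotations about the two lines. Their span is invariant under brackets with $X$ and $X'$, so it equals $\mathfrak a$. Choose a basis $\Ad(b_1)X_1,\dots,\Ad(b_6)X_6$ among them. The map $s\mapsto\prod_ib_i\exp(s_iX_i)b_i^{-1}$ has rank $6$ at $s=0$. It is obtained by freezing some of the angles in the product map $\mathbb T^{2M}\to H$, once $M$ is large. Hence that map has rank $6$ at some point.

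This condition is open in the tetrahedron. By compactness one $M$ works for the whole family, and some $6\times6$ minor $D$ of the differential, computed in a right-invariant frame, has $\sup|D|\geq c$. Since $D$ is a trigonometric polynomial of bounded degree, the Remez inequality gives $|\{|D|\leq\tau\}|\leq C\tau^c$. Let $\nu_2$ be the part of $\nu$ coming from this set. On its complement, freeze all the angles except the six belonging to $D$. By B\'ezout's theorem the resulting map is at most $C$-to-one, so by the change of variables formula its image measure has density at most $C/\tau$. Averaging over the frozen angles proves \eqref{split}.

\emph{Step 2: An $L^2$ estimate.} Let $G$ be the isometry group of $\R^n$. Write its elements as $a=(x,U)$; the measure $dx\,dU$ is bi-invariant. Let $\Pi$ and $\Pi'$ average functions on $G$ over right multiplication by the rotations about $\ell$ and $\ell'$ respectively. They are orthogonal projections on $L^2(G)$ and contractions on every $L^p(G)$. Put
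\[u=g_0-P_tg_0,\qquad F(a)=u(av_0)\,g_1(av_1),\]
and suppose that $\|g_0\|_2=\|g_1\|_\infty=1$. Then $\|F\|_2\leq1$ and $\Pi'F=F$. The spectral theorem for the positive operator $\Pi'\Pi\Pi'$ and H\"older's inequality give
\begin{equation}\label{power}
\|\Pi F\|_2^{2M}\leq\langle(\Pi'\Pi\Pi')^MF,F\rangle\leq\Bigl\|\int_HF(\cdot\,b)\,d\nu(b)\Bigr\|_2.
\end{equation}

The contribution of $\nu_2$ is at most $C\tau^c$. Write $b=(y,Z)\in\R^3\times SO(3)$, and let $\psi(y,Z)\leq C/\tau$ be the density of $\nu_1$. It is supported in $|y|\leq C$. Since $v_1=0$, we have
\[F(ab)=u(x+Uy+UZv_0)\,g_1(x+Uy).\]
Fix $y$ and bound $|g_1|$ by $1$. As $n\geq3$, we have $|\int e(\xi\cdot Uz)\,dU|\leq C(|\xi||z|)^{-1}$. Plancherel's theorem thus gives
\[\iint\Bigl|\int\psi(y,Z)\,u(x+UZv_0)\,dZ\Bigr|^2dx\,dU\leq\frac C{\tau^2}\int\frac{|\wh u(\xi)|^2}{|\xi|}\,d\xi\iint\frac{dZ\,dZ'}{|Z\bar v_0-Z'\bar v_0|}\leq\frac{Ct}{\tau^2}.\]
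Here we used $|\wh u|^2\leq Ct|\xi||\wh g_0|^2$, the bound $|\bar v_0|\geq c$, and the integrability of the inverse distance on the two-dimensional sphere. By Minkowski's inequality in $y$, the right side of \eqref{power} is at most $C(\tau^c+t^{1/2}/\tau)$. Taking $\tau=t^{1/4}$ we conclude, with a new $c>0$, that
\[\|\Pi F\|_2\leq Ct^c\,\|g_0\|_2\|g_1\|_\infty.\]

\emph{Step 3: Interpolation.} Trivially $\|\Pi F\|_{K-2}\leq2\|g_0\|_\infty\|g_1\|_{K-2}$. Bilinear interpolation, with weight $2/K$ on the estimate of Step 2, yields
\[\|\Pi F\|_{K/2}\leq Ct^{2c/K}\|g_0\|_K\|g_1\|_K.\]
Since rotations about $\ell$ fix $v_2,\dots,v_n$, the form in \eqref{smooth} equals $\int_G\Pi F(a)\prod_{j\geq2}g_j(av_j)\,da$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prune}]
Rescale so that $R=1$, and write $B_\rho$ for the ball of radius $\rho$ about the origin. For $t\leq1/2$ and $s^2=1-t^2$,
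\[\|P_tg\|_2^2-\|P_1g\|_2^2=\iint\bigl(P_tg(x+y)-P_1g(x)\bigr)^2\varphi_s(y)\,dy\,dx.\]
So both sides of \eqref{L2} are integrals in $x$, and the strict inequality holds between the integrands at some $x$. After translating $g$ and multiplying it by a constant, we may assume that $P_1g(0)=1$ and
\begin{equation}\label{local}
\sum_{m\geq0}2^{-\beta m}\int_{B_{3+\sqrt n}}(P_{t_m}g-1)^2\leq C\eps_*.
\end{equation}

For each $m$ partition $\R^n$ into a grid of cubes of side $t_m$. Call such a cube \emph{heavy} if it meets $B_3$ and the mean $\alpha$ of $g$ over it exceeds $2e^{\pi n}2^{\beta m}$. On a heavy cube $P_{t_m}g\geq e^{-\pi n}\alpha\geq2$, so $(P_{t_m}g-1)^2\geq c\,2^{\beta m}\alpha$. By \eqref{local}, the integral of $g$ over the union $\Omega$ of all heavy cubes is at most $C\eps_*$.

Let $g'=g\,1_{B_3\setminus\Omega}$. Then $\|g'\|_1\leq CP_1g(0)=C$. The mean of $g'$ on every cube of the $m$-th grid is at most $C2^{\beta m}$, so $\|P_{t_m}g'\|_\infty\leq C2^{\beta m}$. Consequently $\ga_{t_m}[g']\leq C2^{\kappa m/2}$. With $t=t_{m_0}$ and $m_0\geq2$, the estimate \eqref{high} gives
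\begin{equation}\label{last}
\mu[g]\geq\mu[g']\geq\mu[P_tg']-C2^{-\kappa m_0/2}.
\end{equation}

If $x\in B_2$ and $y\notin B_3$, then $|x-y|\geq|y|/3$ and hence $\varphi_t(x-y)\leq Ct\,\varphi_1(y)$. Therefore $\int_{B_2}P_t(g-g')\leq C(\eps_*+t)$. Together with \eqref{local}, this shows that $P_tg'\geq1/2$ on $B_2$, outside a set of measure at most $C(2^{\beta m_0}\eps_*+2^{-m_0})$. A tuple of diameter at most $1$ whose first point is in $B_1$ lies in $B_2$, so
\[\mu[P_tg']\geq2^{-K}\bigl(|B_1|-C(2^{\beta m_0}\eps_*+2^{-m_0})\bigr).\]
Choosing first $m_0$ large and then $\eps_*$ small makes the right side of \eqref{last} positive.
\end{proof}

\end{document}
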